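\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathbb O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Comparison of canonical and $p$-canonical bases in fixed rank}
\bigskip

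{\small
\begin{quote}
\noindent{\em Abstract.}
We show that torsion explosion already happens inside a single quantum group. In each simply laced finite type other than $A_1,\dots,A_5$ and $D_4$, the $p$-canonical and canonical bases differ in height at most $d$ for primes $p$ as large as $\exp(d^{1/2-o(1)})$. For almost every prime, the first difference occurs at a height between $(\log p)^{1-o(1)}$ and $(\log p)^{4+o(1)}$. The same holds for the $q$-Schur algebras $S_q(d,n)$ with $n\geq 5$ fixed. The proof uses Jacobi polynomials to diagonalize a family of intersection forms of very large rank.
\end{quote}
}
\bigskip

\section{Introduction}

A categorification of a quantum group gives it one basis for each ground field. In characteristic $0$ this is Lusztig's {\bf canonical basis}, and in characteristic $p$ it is the {\bf $p$-canonical basis}. In any one weight the two agree once $p$ is large enough, and a basic question is how large that has to be.

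We'll study this question in two settings. First, let $\fg$ be a simple Lie algebra of type ADE. The $p$-canonical basis of $U_q^+(\fg)$ comes from projective modules over the Khovanov--Lauda--Rouquier (KLR) algebras $R_\nu$. It agrees with the canonical basis in weight $\nu$ exactly when every simple $R_\nu$-module in characteristic $0$ stays simple modulo $p$. Let $d_\fg(p)$ be the least height of a weight in which this fails, or $\infty$ if there is none.

Second, the $q$-Schur algebra $S_q(d,n)$ has a $p$-canonical basis given by parity sheaves on pairs of $n$-step flags in $\C^d$. Webster \cite{Web} showed that it consists of the nonzero images of the $p$-canonical basis vectors of $\dot U(\mathfrak{sl}_n)$. Let $d_n(p)$ be the least $d$ for which it differs from the canonical basis.

\begin{itheorem}\label{main}
Let $d(p)=d_\fg(p)$ for a fixed $\fg$ not of type $A_1,\dots,A_5$ or $D_4$, or let $d(p)=d_n(p)$ for a fixed $n\geq 5$. There is a constant $c>0$ with the following properties.
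\begin{enumerate}
\item For every large $d$ there is a prime $p>\exp(c\sqrt{d/\log d})$ with $d(p)\leq d$.
\item For every $\varepsilon>0$, the inequalities
\[ c\,\frac{\log p}{\log\log p}\;\leq\; d(p)\;\leq\;(\log p)^{4+\varepsilon}\]
hold for a set of primes of density $1$.
\end{enumerate}
\end{itheorem}

Kleshchev and Ram \cite[Conj.~7.3]{KR} conjectured that $d_\fg(p)$ is always infinite, as a finite type analogue of the James conjecture. Williamson \cite{Wil14} found a counterexample for $p=2$ in type $A_5$, using the Kashiwara--Saito singularity \cite{KaS}. Kleshchev and Steinberg \cite[Prob.~4.7]{KSt} then asked what lower bound on $p$ makes the conjecture true in a given weight. Theorem \ref{main} shows that no bound polynomial in the height works, even in the one type $A_6$ or $D_5$. The types it covers are exactly those whose preprojective algebra is wild \cite[Prop.~3.3]{GLS}.

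Large torsion primes are well known when the rank is allowed to grow. Williamson \cite{Wil17a,Wil17b} proved that they grow at least exponentially in $d$ for the full flag variety of $GL_d$. Goertzen, Lacabanne, Tubbenhauer and Vaz \cite{GLTV} recently obtained every prime $p$ with $d=O(\log p)$, using permutations whose Robinson--Schensted shapes have at most three rows. In both constructions the number of steps in the flags grows with $p$. Polo's examples and McNamara's variants \cite{McN}, described in \cite[\S3]{BT}, use a bounded number of matrix blocks, but their primes are only linear in $d$. We know of no earlier superpolynomial bound in a fixed finite type.

The exponential constructions choose, from exponentially many Schubert varieties, one with a suitable $1\times 1$ intersection form. In fixed rank there are only polynomially many orbits to choose from, so a single form has to account for many primes at once. The following result produces such primes explicitly.

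\begin{itheorem}\label{explicit}
Let $m\geq 3$ be odd, let $J\subset\{0,\dots,m-1\}$ be nonempty, and put
\[ a=\sum_{j\in J}(2j+1),\qquad \Delta=\prod_{j\in J}(m+j)-\prod_{j\in J}(m-1-j).\]
If $p>2m$ is a prime dividing $\Delta$, then
\[ d_5(p)\leq 4a+3m-1,\qquad d_{D_5}(p)\leq 5a+6m-6,\qquad d_{A_6}(p)\leq 8a+9m-9.\]
\end{itheorem}

For example, $m=9$ and $J=\{0,1,2,3,4\}$ give $\Delta=120\cdot 1231$. So the prime $1231$ appears by degree $126$ for five-step flags, and by height $173$ in type $D_5$. The proofs have three steps.
\begin{itemize}
\item In Section \ref{sec:diag}, we block diagonalize a form on the product of a Grassmannian and a blown-up projective space. The blocks are indexed by sets of integers, and the block of $J$ is a unit times $\Delta$.
\item In Section \ref{sec:real}, we realize this form as a local intersection form in each of the three cases. This proves Theorem \ref{explicit}.
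\item In Section \ref{sec:expl}, an elementary counting argument finds large prime factors of the numbers $\Delta$. This proves Theorem \ref{main}.
\end{itemize}
We do not treat the excluded types. Nor do we know the true exponent in Theorem \ref{main}(2), or whether its upper bound holds for all large primes.

\section{Background}

All varieties are complex, and $\Bbbk$ denotes a field of coefficients.

\subsection{Parity sheaves and $p$-canonical bases}

Let $\Omega$ be a Dynkin quiver and $V=\bigoplus V_i$ a graded space of dimension vector $\nu$. Let $X$ be the space of representations of $\Omega$ on $V$, with its action of $G=\prod GL(V_i)$. A {\bf Lusztig map} is a projection $\pi\colon\tilde X\to X$, where $\tilde X$ parametrizes a representation together with a flag of subrepresentations. The flag has a fixed type, and each subquotient is supported on one vertex. We use two results of Maksimau.
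\begin{itemize}
\item The algebra $R_\nu\otimes\Bbbk$ is the equivariant Ext-algebra of the sum of the complexes $\pi_*\Bbbk$ for complete flags, and its indecomposable graded projectives correspond to their indecomposable summands \cite[Th.~1.1]{Mak15}. In characteristic $0$ this is due to Rouquier \cite{Rou} and Varagnolo and Vasserot \cite{VV}.
\item The fibers of Lusztig maps have no odd cohomology over any field \cite{Mak19}.
\end{itemize}
Thus the indecomposable projectives correspond to the parity sheaves $\cE_O^\Bbbk$ of \cite{JMW}, one for each orbit $O\subset X$. Their classes form the $p$-canonical basis for $\Bbbk=\Fp$ and the canonical basis for $\Bbbk=\Q$. The reformulation in terms of simple modules is Brauer reciprocity; see \cite[\S\S2, 3.7]{Wil14}.

For the Schur algebra, we take $X$ to be a product of two varieties of $n$-step flags in $\C^d$, with the diagonal action of $G=GL_d$. Again the bases are given by the parity sheaves $\cE^\Bbbk_O$ \cite[\S2.2]{Web}. Pullback and pushforward along projections of partial flag varieties preserve even complexes \cite[\S4.1]{JMW}.

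In both settings there are finitely many orbits and the stabilizers are connected. The {\bf character} of a parity complex is the list of graded dimensions of its stalks. Monomials in the Chevalley generators span the algebra, and the corresponding complexes have characters independent of $\Bbbk$. Hence the two bases agree exactly when $\cE_O^{\Fp}$ and $\cE_O^\Q$ have the same character for every $O$. When they do not, we call $p$ {\bf exceptional} for $X$.

\subsection{Intersection forms}

\begin{definition}
Let $F$ be a smooth connected projective variety with torsion-free even cohomology, and let $e\in H^*(F;\Z)$. The pair $(F,e)$ {\bf degenerates at $p$} if the form $(\alpha,\beta)\mapsto\int_F\alpha\beta e$ on $H^*(F;\Z)$ has smaller rank over $\Fp$ than over $\Q$.
\end{definition}

We write $e(\cN)$ for the Euler class of a vector bundle $\cN$; it depends only on the class of $\cN$ in $K$-theory. The following criterion is the one used in \cite{Wil17b,McN}.

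\begin{lemma}\label{criterion}
Let $\pi\colon\tilde X\to X$ be a proper equivariant map from a smooth connected variety, whose fibers have no odd cohomology over any field. Suppose that the reduced fiber $F$ over a point of an orbit $O$ is smooth and connected. Let $\cN$ be the normal bundle of $\pi^{-1}(O)$ in $\tilde X$, restricted to $F$. If $(F,e(\cN^*))$ degenerates at $p$, then $p$ is exceptional.
\end{lemma}
\begin{proof}
The complex $\pi_*\Bbbk$ is parity, and its character is independent of $\Bbbk$. By \cite[Prop.~3.2, Th.~3.13]{JMW}, the total multiplicity of the shifts of $\cE^\Bbbk_O$ in it is the rank over $\Bbbk$ of the intersection form of $F$ inside the preimage of a normal slice to $O$. The normal bundle of $F$ in that preimage is $\cN$, so this form is $\int_F\alpha\beta\, e(\cN)$, and $e(\cN)=\pm e(\cN^*)$. The characters of parity sheaves are triangular. So if $p$ were not exceptional, the multiplicities over $\Fp$ and $\Q$ would agree.
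\end{proof}

\begin{lemma}\label{restrict}
Let $\iota\colon F'\to F$ be a morphism such that $\iota^*$ is surjective on integral cohomology. Then $(F,\iota_*e')$ degenerates at $p$ if and only if $(F',e')$ does.
\end{lemma}
\begin{proof}
By the projection formula, the first form is the pullback of the second along the surjection $\iota^*$.
\end{proof}

\section{Diagonalization}\label{sec:diag}

In this section and the next, we fix $m,J,a,p$ as in Theorem \ref{explicit} and put $k=|J|$.

Let $L$ be the tautological line bundle on $\PP^{a-1}$, and let $Y$ be the variety of lines $\ell\subset L\oplus\mathcal O$. This is the blow-up of $\PP^a$ at a point. Put $y=c_1(L^*)$ and $h=c_1(\ell^*)$. Let $\Gr$ be the Grassmannian of $k$-dimensional quotients of $\C^m$, and let $x_1,\dots,x_k$ be the Chern roots of the universal quotient.

\begin{theorem}\label{diag}
The pair $(Y\times\Gr,\,e_0)$ degenerates at $p$, where
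\[ e_0=\prod_{i=1}^k(x_i+y)^{m-1}(x_i+h).\]
\end{theorem}

We work over $\OO=\Z_{(p)}$. Let $H=\OO[y,h]/(h^2-hy)$, graded with $y$ and $h$ in degree $1$. For $u\in H$, write $u^+$ and $u^-$ for its values at $(y,h)=(1,1)$ and $(1,0)$. For $i\geq 1$, the component $H_i$ has basis $y^i,y^{i-1}h$, so $u\mapsto(u^+,u^-)$ is an isomorphism $H_i\cong\OO^2$. We have $H^*(Y;\OO)=H/(y^a)$ and $\int_Yy^{a-1}h=1$. Therefore
\begin{equation}\label{intY}
\int_Yu=u^+-u^-\qquad\text{for }u\in H_a.
\end{equation}
For $f,g\in H[x]$, let $\langle f,g\rangle\in H$ be the coefficient of $x^{m-1}$ in $fg\,(x+y)^{m-1}(x+h)$.

\begin{lemma}\label{jacobi}
There are polynomials $P_0,\dots,P_{m-1}\in H[x]$, with $P_j$ homogeneous of degree $j$ and monic of degree $j$ in $x$, such that $\langle P_i,P_j\rangle=0$ for $i\neq j$. The norm $\gamma_j=\langle P_j,P_j\rangle$ lies in $H_{2j+1}$, and for some unit $\epsilon_j\in\OO$ we have
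\[ \gamma_j^+=(m+j)\,\epsilon_j,\qquad\gamma_j^-=(m-1-j)\,\epsilon_j.\]
\end{lemma}
\begin{proof}
Put $\omega_l=(1+1/x)^l$. The two specializations of the form are $\Res_{x=0}fg\,\omega_l$, with $l=m$ for $+$ and $l=m-1$ for $-$. Following Rodrigues' formula for Jacobi polynomials \cite[\S4.3]{Sze}, set
\[ P_{j,l}=\frac{j!}{(2j)!}\,\omega_l^{-1}\frac{d^j}{dx^j}\Big(x^j(1+x)^j\omega_l\Big).\]
By the Leibniz rule this is a polynomial, with coefficients in $\OO$ since $p>2m$. Expanding at $x=\infty$ shows that it is monic of degree $j$. Integration by parts gives
\[ \Res f\,P_{j,l}\,\omega_l=(-1)^j\frac{j!}{(2j)!}\Res f^{(j)}\,x^{j-l}(1+x)^{j+l}.\]
This vanishes when $\deg f<j$. When $f$ is monic of degree $j$, it equals
\begin{equation}\label{norm}
(-1)^j\binom{2j}{j}^{-1}\binom{l+j}{2j+1}.
\end{equation}

Since $P_{j,m}$ and $P_{j,m-1}$ are both monic and $H_i\cong\OO^2$ for $i\geq1$, they are the two specializations of a unique homogeneous $P_j\in H[x]$ of degree $j$. The element $\langle P_i,P_j\rangle\in H_{i+j+1}$ is determined by its specializations, which proves orthogonality. For $l=m$, the number \eqref{norm} is a unit because $m+j<p$. Replacing $l=m$ by $l=m-1$ multiplies it by $(m-1-j)/(m+j)$.
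\end{proof}

\begin{proof}[Proof of Theorem \ref{diag}]
Let $\delta$ be the Vandermonde determinant in $x_1,\dots,x_k$. For each $k$-element subset $I\subset\{0,\dots,m-1\}$, put
\[ P_I=\delta^{-1}\det\big(P_j(x_i)\big)_{j\in I,\;1\leq i\leq k}.\]
These classes are unitriangular combinations of the Schur classes of $\Gr$. They therefore form a basis of $H^*(Y\times\Gr;\OO)$ over $H^*(Y;\OO)$.

For a symmetric polynomial $f$, the integral $\int_{\Gr}f$ is the coefficient of $(x_1\cdots x_k)^{m-1}$ in $\pm f\delta^2/k!$, with a sign depending only on $k$. Expanding the two determinants gives
\[ \int_{\Gr}P_IP_{I'}\,e_0=\pm\det\big(\langle P_j,P_{j'}\rangle\big)_{j\in I,\,j'\in I'}.\]
By Lemma \ref{jacobi}, this is zero for $I\neq I'$, and is $\pm\gamma_I$ for $I=I'$, where $\gamma_I=\prod_{j\in I}\gamma_j$. Thus over $\OO$ our form is the orthogonal direct sum, over all $I$, of the forms $\pm\int_Yuu'\gamma_I$ on $H^*(Y;\OO)$.

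The class $\gamma_J$ has degree $a=\dim Y$. So the summand for $J$ has just one entry which can be nonzero, namely the one with $u=u'=1$. By \eqref{intY}, up to sign this entry is
\[ \gamma_J^+-\gamma_J^-=\Delta\prod_{j\in J}\epsilon_j.\]
Since $\Delta>0$ and $p\mid\Delta$, this summand has rank $1$ over $\Q$ and rank $0$ over $\Fp$. No summand can gain rank modulo $p$.
\end{proof}

\begin{remark}
The pair $(Y\times\Gr,e_0)$ depends only on $m,k$ and $a$. All the sets $J$ with the same size and the same sum therefore contribute to one and the same form.
\end{remark}

\section{Realization}\label{sec:real}

The class $e_0$ involves many copies of the line bundle $L$, and a fixed quiver has only boundedly many arrows. We first obtain these copies from a representation of the Kronecker quiver.

\subsection{Multiples of a polynomial}

Fix $s\geq 1$, and write $\C[t]_{<r}$ for the polynomials of degree less than $r$. Consider the spaces
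\[ A=\C[t]_{<a+s-1}\;\subset\; B=\C[t]_{<a+s}\;\subset\; U=B\oplus\C,\qquad C=\C^m.\]
We write $S_A,S_B,S_U,S_C$ for subspaces of these, of dimensions $s$, $s+1$, $s+1$, $m-k$. We write $Q_A,Q_B,Q_U,Q_C$ for the quotients, and use the same symbols for the tautological bundles. A primed letter denotes a second copy of a space, with subspaces of the same dimension. Thus $\Gr$ parametrizes $S_C$. Put
\[ Z=\{(S_A,S_B,S_U)\mid S_A\subset S_U\}.\]
The integral cohomology of $Z\times\Gr$ is generated by the Chern classes of the tautological bundles.

\begin{proposition}\label{kronecker}
Suppose that either $s=m-1$ and $\mathcal S=S_U$, or $2s=m-1$ and $\mathcal S=S_A\oplus S_U$. Then $Z\times\Gr$, with the Euler class of
\begin{equation}\label{core}
\Hom(S_A\oplus S_U,Q_B)\oplus\Hom(\mathcal S,Q_C),
\end{equation}
degenerates at $p$.
\end{proposition}
\begin{proof}
In $K$-theory, the first summand is $2\Hom(S_A,Q_B)+\Hom(S_U/S_A,Q_B)$. We treat these two terms in turn.

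Multiplication by $1$ and by $t$ gives a section of $\Hom(S_A,Q_B)^{\oplus2}$ on the variety of pairs $(S_A,S_B)$. It vanishes where $S_A+tS_A\subset S_B$. We claim that any $s$-dimensional $S\subset\C[t]$ with $\dim(S+tS)\leq s+1$ has the form $f\,\C[t]_{<s}$. This is clear for $s=1$. In general, degrees show that $\dim(S+tS)>\dim S$ for every nonzero $S$. Hence $S'=\{g\in S\mid tg\in S\}$ has dimension $s-1$, and $S'+tS'=S$ if $s>1$. The claim follows by induction.

The zero set is therefore the image of the injective map
\[ \PP^{a-1}=\PP(\C[t]_{<a})\ni[f]\longmapsto\big(f\,\C[t]_{<s},\;f\,\C[t]_{<s+1}\big).\]
It has the expected dimension, which is $(2s+1)(a-1)-2s(a-1)=a-1$.

It is also generically reduced. Indeed, when $\deg f=a-1$, both $Q_A$ and $Q_B$ are identified with $\C[t]/(f)$. A tangent vector to the zero scheme is then a map $\psi\colon S_B\to\C[t]/(f)$ with $\psi(tg)=t\psi(g)$ for $g\in S_A$. Such a map is determined by $\psi(f)$, so the tangent space has dimension at most $a-1$. Thus the Euler class is the pushforward of $[\PP^{a-1}]$.

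On $\PP^{a-1}$ we have $S_A\cong L^{\oplus s}$ and $S_B/S_A\cong L$. The projection $U\to B$ induces a surjection $U/S_A\to Q_B$ with kernel $L\oplus\mathcal O$. On the bundle of lines $S_U/S_A\subset U/S_A$, it gives a section of $\Hom(S_U/S_A,Q_B)$, which vanishes transversally along $Y$.

We obtain a map $\iota\colon Y\to Z$ with $\iota_*1=e(\Hom(S_A\oplus S_U,Q_B))$. The map $\iota^*$ is surjective, since $y$ and $h$ are the restrictions of $-c_1(S_B)+c_1(S_A)$ and $-c_1(S_U/S_A)$. In both cases $\iota^*\mathcal S$ has class $(m-1)[L]+[\ell]$, so $e(\Hom(\mathcal S,Q_C))$ restricts to $e_0$. Now apply Lemma \ref{restrict} and Theorem \ref{diag}.
\end{proof}

\subsection{Five-step flags}

\begin{proof}[Proof of Theorem \ref{explicit} for the Schur algebra]
Take $s=(m-1)/2$ and
\[ \C^d=B\oplus U'\oplus C\oplus A\oplus U,\qquad\text{so that } d=4a+3m-1.\]
Our base point is the pair of flags formed by the partial sums in the orders $(B,U',C,A,U)$ and $(C,U',B,U,A)$. Both have third term $W=B\oplus U'\oplus C$. Let $X$ be the variety of pairs $(W_\bullet,W'_\bullet)$ of flags of these two types. The base flags are opposite on $W$ and on $\C^d/W$. Hence their orbit $O$ is open in the locus $W_3=W_3'$.

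Let $\tilde X$ parametrize a point of $X$ together with subspaces
\[ S_1\subset S_2\subset S\supset S_2'\supset S_1',\qquad K_4\supset K\subset K_4',\]
subject to
\[ S_i\subset W_i,\quad S_i'\subset W_i',\quad S\subset W_3\cap W'_3,\quad W_3+W'_3\subset K,\quad W_4\subset K_4,\quad W_4'\subset K_4'.\]
The dimensions of the new subspaces are those of
\begin{equation}\label{fiber}
\begin{gathered}
S_1=S_B,\quad S_2=S_B+S_{U'},\quad S=S_B+S_{U'}+S_C,\quad S_2'=S_C+S_{U'},\quad S'_1=S_C,\\
K_4=W+A+S_U,\quad K=W+S_A+S_U,\quad K_4'=W+S_A+U.
\end{gathered}
\end{equation}

We can pass from $W_\bullet$ to the flag $S\subset K$ by inserting and forgetting one subspace at a time. Insert $S_1$, forget $W_1$, insert $S_2$, forget $W_2$, insert $S$ and $K_4$, forget $W_4$, insert $K$, and forget everything except $S$ and $K$. The primed data reverse these steps. Thus $\tilde X$ is a generalized Bott--Samelson variety. It is smooth, and the fibers of $\pi\colon\tilde X\to X$ have no odd cohomology.

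Consider a point of the fiber $F$ over the base point. The space $S_2\cap S_2'$ lies in $U'$, and has dimension at least $\dim S_2+\dim S_2'-\dim S=s+1$. Since $S$ contains $S_1\oplus(S_2\cap S'_2)\oplus S_1'$, comparing dimensions shows that the first line of \eqref{fiber} holds for unique $S_B,S_{U'},S_C$. The spaces $K_4$ and $K_4'$ determine $S_U$ and $S_A$, and $K=K_4\cap K_4'$ by dimension. So $F$ is the product of the five Grassmannians in \eqref{fiber}.

The map remembering only $(S,W_3,W_3',K)$ is a tower of Grassmannian bundles. Near $F$, the subvariety $\pi^{-1}(O)$ is the preimage under this map of the diagonal $W_3=W'_3$. That diagonal has normal bundle $\Hom(W_3/S,K/W_3)$. Consequently
\[ \cN^*=\Hom(S_A\oplus S_U,\;Q_B\oplus Q_{U'}\oplus Q_C).\]
The identity map $U\to U'$ gives a transverse section of $\Hom(S_U,Q_{U'})$, which cuts out $S_U=S_{U'}$. On this locus, the inclusion $A\subset U$ gives a transverse section of $\Hom(S_A,Q_{U'})$, which cuts out $Z\times\Gr$. The remaining summands form \eqref{core} with $\mathcal S=S_A\oplus S_U$. By Proposition \ref{kronecker} and Lemmas \ref{restrict} and \ref{criterion}, the prime $p$ is exceptional.
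\end{proof}

\subsection{Dynkin quivers}

Color the vertices of a Dynkin quiver $\Omega$ even and odd, so that each arrow joins opposite colors. In this subsection $i$ always denotes an even vertex and $j$ an odd one. Let $\hat\Omega$ be obtained by splitting each $i$ into a sink $i^-$, which receives the arrows ending at $i$, and a source $i^+$, which emits those starting at $i$. A representation $\hat M$ of $\hat\Omega$ gives a representation $M$ of $\Omega$, with $V_i=V_{i^-}\oplus V_{i^+}$.

Call $\hat M$ {\bf admissible} if its orbit is open and each $i$ satisfies one of the following conditions:
\begin{itemize}
\item $V_{i^+}=0$;
\item the map $\bigoplus_{j\to i}V_j\to V_{i^-}$ is surjective and the map $V_{i^+}\to\bigoplus_{i\to j}V_j$ is injective.
\end{itemize}

\begin{lemma}\label{layers}
Let $\hat M$ be admissible, and let $F\neq\emptyset$ be the variety of its subrepresentations $S$ of a given dimension vector, with quotients $Q$. Then $F$ is smooth, and it is the fiber over $M$ of a Lusztig map. In the notation of Lemma \ref{criterion}, the $K$-theory class of $\cN^*$ is
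\[ \sum_{i\to j}\Hom(S_j,Q_{i^-})+\sum_{j\to i}\Hom(S_{i^+},Q_j)-\sum_i\Hom(S_{i^+},Q_{i^-}).\]
\end{lemma}
\begin{proof}
Let $\tilde X$ parametrize a representation $\xi$ of $\Omega$ on $V$, together with subspaces $S_j\subset V_j$ and $S_{i^-}\subset K_i\subset V_i$, where $\dim K_i=\dim V_{i^-}+\dim S_{i^+}$. We require
\[ \xi(S_{i^-})=0,\quad\xi(K_i)\subset S_j\quad\text{for }i\to j;\qquad \xi(S_j)\subset S_{i^-},\quad\xi(V_j)\subset K_i\quad\text{for }j\to i.\]
These are the conditions for stability of the flag which successively adds all $S_{i^-}$, all $S_j$, all $K_i$, all $V_j$ and all $V_i$. Vertices of one color are not adjacent, so we may add them one at a time. Hence $\tilde X\to X$ is a Lusztig map.

For $\xi=M$, admissibility forces $S_{i^-}\subset V_{i^-}\subset K_i$. Setting $S_{i^+}=K_i/V_{i^-}$ identifies the fiber with $F$.

The variety $F$ is the zero locus of a section of $\bigoplus_{b\to b'}\Hom(S_b,Q_{b'})$ on a product of Grassmannians, where the sum is over the arrows of $\hat\Omega$. The orbit of $\hat M$ is open, so by generic smoothness this section is transverse. Thus $F$ is smooth, and
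\[ [TF]=\sum_b\Hom(S_b,Q_b)-\sum_{b\to b'}\Hom(S_b,Q_{b'}).\]

The variety $\tilde X$ is a vector bundle over a product of flag varieties. Its fiber has class $\Hom(K_i/S_{i^-},S_j)+\Hom(V_i/K_i,V_j)$ for an arrow $i\to j$, and $\Hom(S_j,S_{i^-})+\Hom(Q_j,K_i)$ for an arrow $j\to i$. On $F$ we have $[K_i/S_{i^-}]=[Q_{i^-}]+[S_{i^+}]$ and $V_i/K_i=Q_{i^+}$. So $[T\tilde X|_F]$ is the sum of $\sum_b\Hom(S_b,Q_b)$ and the following terms:
\begin{align*}
&\Hom(V_{i^-},V_{i^+})-\Hom(Q_{i^-},S_{i^+})&&\text{for each }i,\\
&\Hom(V_{i^+},V_j)-\Hom(S_{i^+},Q_j)+\Hom(Q_{i^-},S_j)&&\text{for each }i\to j,\\
&\Hom(V_j,V_{i^-})-\Hom(S_j,Q_{i^-})+\Hom(Q_j,S_{i^+})&&\text{for each }j\to i.
\end{align*}
The first entries in these three lines are trivial bundles. Their total rank is the dimension of the orbit $O$ of $M$. Indeed, a point of $O$ determines the subspaces $V_{i^-}\subset V_i$, and for fixed subspaces it ranges over an open set of representations of $\hat\Omega$. Subtracting $[TF]$ and the trivial bundle of rank $\dim O$ leaves $[\cN]$, and dualizing gives the formula.
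\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit} in types $D_5$ and $A_6$]
Take $s=m-1$.

For $D_5$, use the arrows $1\to0$, $0\to2$, $0\to3$ and $4\to3$. The vertices $0$ and $4$ are even. Let $\hat M$ be given by
\[ V_1=B\xrightarrow{=}B=V_{0^-},\qquad V_2=A\xleftarrow{=}V_{0^+}=A\hookrightarrow U=V_3,\qquad V_{4^-}=C,\quad V_{4^+}=0.\]
This is admissible, and its total dimension is $5a+6m-6$. With the dimensions of subspaces fixed above, $F=Z\times\Gr$. Lemma \ref{layers} gives
\[ [\cN^*]=\Hom(S_A+S_U,Q_B)+\Hom(S_U,Q_C)+\Hom(S_A,Q_B)-\Hom(S_A,Q_B).\]
This is \eqref{core} with $\mathcal S=S_U$, so Proposition \ref{kronecker} and Lemma \ref{criterion} apply.

For $A_6$, use the quiver $1\to2\to3\to4\to5\leftarrow6$, with $2,4,6$ even. Let $\hat M$ be given by
\begin{gather*}
V_1=B\xrightarrow{=}B=V_{2^-},\qquad V_{2^+}=B'\hookrightarrow V_3=B'\oplus A'\twoheadrightarrow B'=V_{4^-},\\
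V_{4^+}=A\hookrightarrow U=V_5,\qquad V_{6^-}=C,\quad V_{6^+}=0,
\end{gather*}
where the maps through $V_3$ are the inclusion and the projection. This is admissible, and its total dimension is $8a+9m-9$. Take $\dim S_3=2s+1$. A subrepresentation then has $S_{2^+}=S_{4^-}=S_{B'}$ and $S_3=S_{B'}\oplus S_{A'}$. So $F$ is the product of $Z\times\Gr$ with the Grassmannians of $S_{A'}$ and $S_{B'}$.

In Lemma \ref{layers}, the two negative terms $\Hom(S_{B'},Q_B)$ and $\Hom(S_A,Q_{B'})$ cancel against terms from the arrows $1\to2$ and $3\to4$. We are left with
\[ \Hom(S_{B'},Q_B)+\Hom(S_A,Q_{A'})+\Hom(S_{A'},Q_B)+\Hom(S_U,Q_{B'})+\Hom(S_U,Q_C).\]
The identity maps give transverse sections of the first two terms, cutting out the diagonals $S_{B'}=S_B$ and $S_{A'}=S_A$. On this copy of $Z\times\Gr$, the last three terms become \eqref{core} with $\mathcal S=S_U$. We conclude by Proposition \ref{kronecker} and Lemmas \ref{restrict} and \ref{criterion}.
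\end{proof}

\begin{remark}
In type $A_6$, the indecomposable summands of $M$ are the segments $[1,2]$, $[2,4]$, $[3]$, $[4,5]$, $[5]$ and $[6]$. The first four are those occurring at the Kashiwara--Saito point used in \cite{Wil14}.
\end{remark}

\section{Explosion}\label{sec:expl}

Each Dynkin diagram in Theorem \ref{main} contains $A_6$ or $D_5$, and $R_\nu$ depends only on the subdiagram supporting $\nu$. Likewise, five-step flags are $n$-step flags with repeated terms. So Theorem \ref{explicit} gives $d(p)\leq 8a+9m$ in every case of Theorem \ref{main}.

\subsection{Large prime factors}

Let $N=2m-1$ be large; that $m$ is odd means $N\equiv1\pmod4$. Let $\Pi$ be the set of primes between $N/3$ and $N/2$, and put $M=|\Pi|\sim N/(6\log N)$. For $T\subset\Pi$, put
\[ u_T=\prod_{v\in T}(N-v),\qquad w_T=\prod_{v\in T}v.\]
For $J=\{m-1-v\mid v\in T\}$ we have $\Delta=u_T-w_T$ and $a=\sum_{v\in T}(N-2v)\leq N|T|/3$. Hence, for nonempty $T$,
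\begin{equation}\label{test}
p>2m\ \text{ and }\ p\mid u_T-w_T\quad\Longrightarrow\quad d(p)\leq 8N|T|.
\end{equation}

For $v,v'\in\Pi$ we have $v'<N-v<2v'$. So every $u_T$ is coprime to every $w_{T'}$, and the fractions $u_T/w_T$ are distinct. Given a $b$-element subset $\Pi_i\subset\Pi$ and a prime power $q$, let $c_i(q)$ be the number of ordered pairs of distinct subsets $T,T'\subset\Pi_i$ with $q\mid u_Tw_{T'}-u_{T'}w_T$. These differences are nonzero and have absolute value at most $N^{2b}$. Writing $\Lambda$ for the von Mangoldt function, we get
\begin{equation}\label{collide}
\sum_q\Lambda(q)\,c_i(q)\leq 4^b\cdot2b\log N.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We use Chebyshev's method. Put $b=\lfloor M/6\rfloor$ and write $\Pi=\Pi_0\sqcup\Pi_1\sqcup\Pi_2$ with $|\Pi_1|=|\Pi_2|=b$. Consider the $4^b$ sets $T=\Pi_0\cup T_1\cup T_2$ with $T_i\subset\Pi_i$. For any $v\in T$ we have $u_T-w_T\geq(N-2v)u_{T\setminus\{v\}}$, so
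\[ (N/2)^{2M/3-1}\leq u_T-w_T\leq N^M.\]

Suppose that a prime power $q$ divides $u_T-w_T$. Then $u_T$ and $w_T$ are units modulo $q$, and the product of $u_{T_1}/w_{T_1}$ and $u_{T_2}/w_{T_2}$ is a residue independent of $T_1$ and $T_2$. By Cauchy--Schwarz, the number of such $T$ is at most
\[ \sqrt{(2^b+c_1(q))(2^b+c_2(q))}\leq2^b+\tfrac12\big(c_1(q)+c_2(q)\big).\]

Let $z$ be the largest prime dividing any of these numbers $u_T-w_T$. The sum of $\Lambda(q)$ over the powers $q\leq N^M$ of primes up to $z$ is at most $zM\log N$. Summing $\log(u_T-w_T)$ over $T$ and applying \eqref{collide} gives
\[ 4^b\Big(\frac{2M}3-1\Big)\log\frac N2\;\leq\;2^bzM\log N+4^b\,\frac M3\log N.\]
Thus $z\geq2^{b-2}$ for large $N$. In particular $z>2m$, so $d(z)\leq8NM$ by \eqref{test}. Given $d$, take the largest allowed $N$ with $8NM\leq d$. Then $b$ has order $\sqrt{d/\log d}$, as required.
\end{proof}

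For the next proof we need Scherk's theorem \cite{Sch}. Let $\Sigma,\Sigma'$ be finite subsets of an abelian group, both containing $1$. If $\sigma\sigma'=1$ with $\sigma\in\Sigma$ and $\sigma'\in\Sigma'$ only for $\sigma=\sigma'=1$, then $|\Sigma\Sigma'|\geq|\Sigma|+|\Sigma'|-1$.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}(2)]
Fix $\eta>0$ and let $z$ be large. Put $b=\lceil\log_2z\rceil$ and $r=\lceil(\log z)^{1+\eta}\rceil$, and choose $N\sim(\log z)^{2+2\eta}$ with $N\equiv1\pmod 4$. Then $M\geq rb$, so we can choose disjoint $b$-element subsets $\Pi_1,\dots,\Pi_r$ of $\Pi$.

For a prime $\sqrt z<p\leq z$, let $\Sigma_i(p)\subset\Fp^\times$ be the set of residues of $u_T/w_T$ with $T\subset\Pi_i$. By Cauchy--Schwarz, $|\Sigma_i(p)|\geq4^b/(2^b+c_i(p))$. Summing over these primes and using \eqref{collide}, we find
\begin{equation}\label{average}
\sum_{\sqrt z<p\leq z}\frac1{|\Sigma_i(p)|}\leq\frac z{2^b}+\frac{4b\log N}{\log z}\leq7\log N.
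\end{equation}

Call such a prime $p$ {\bf bad} if it divides no $u_T-w_T$ with $\emptyset\neq T\subset\Pi_1\cup\dots\cup\Pi_r$. For bad $p$, Scherk's theorem applies to $\Sigma_1(p)\cdots\Sigma_{i-1}(p)$ and $\Sigma_i(p)$ for each $i$. All these sets lie in $\Fp^\times$, so $\sum_i|\Sigma_i(p)|\leq p+r\leq2z$. It follows that
\[ \sum_{i=1}^r\frac1{|\Sigma_i(p)|}\geq\frac{r^2}{2z}.\]
Comparing with \eqref{average}, the number of bad primes is at most $14z\log N/r=o(z/\log z)$. Every other prime in $(\sqrt z,z]$ satisfies
\[ d(p)\leq8Nrb=O\big((\log p)^{4+3\eta}\big)\]
by \eqref{test}. Now take $\eta=\varepsilon/4$.
\end{proof}

\subsection{Counting exceptional primes}

The lower bound comes from estimating a minor, as in the corresponding count for full flag varieties in \cite[Lem.~4I.1]{GLTV}.

\begin{proposition}\label{count}
For fixed $\fg$ or fixed $n$, the number of primes with $d(p)\leq d$ is at most $\exp(O(d\log d))$.
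\end{proposition}
\begin{proof}
Pairs of $n$-step flags in $\C^d$ correspond to representations, with all maps injective, of the $A_{2n-1}$ quiver oriented towards its middle vertex \cite[\S4.1]{Wil14}. These form an open set, and an indecomposable parity sheaf restricts to an indecomposable one or to zero on an open set \cite[Prop.~2.11]{JMW}. So $d_{A_{2n-1}}(p)\leq(2n-1)d_n(p)$, and it suffices to treat KLR algebras. There are polynomially many weights of height at most $d$, so we may fix one weight $\nu$, of height $d$.

We recall some facts from \cite{KL}. The center $\mathsf S$ of the integral algebra $R=R_\nu$ is a ring of symmetric polynomials. The polynomial representation $P$ is faithful, and free of rank $d!$ over $\mathsf S$. Let $\bar R$ and $\bar P$ be the quotients by the positive degree part $\mathsf S_+$. Over any field, the simple graded $R$-modules are, up to shift, the simple $\bar R$-modules, and they are absolutely simple. Consider the form
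\[ \tau(u,v)=\operatorname{tr}_{\bar P}(uv)\quad\text{on }\bar R.\]

By Cayley--Hamilton, an element of $R\otimes\Q$ which kills $\bar P$ is nilpotent in $\bar R\otimes\Q$. So every simple module $D_O$ over $\Q$ occurs in $\bar P\otimes\Q$, and $\tau$ has rank $\sum_O(\dim D_O)^2$ over $\Q$. Over $\Fp$ it kills the radical, so its rank is at most $\sum_O(\dim D'_O)^2$, where the $D'_O$ are the simple modules in characteristic $p$. By Brauer reciprocity, $D'_O$ is a composition factor of the reduction of $D_O$. Hence the rank of $\tau$ drops at every exceptional prime.

The group $\bar R$ is spanned by $(d!)^2$ elements, each a product of at most $d^2$ of the standard generators. The module $\bar P$ is a sum of cohomology rings of products of flag varieties. Each generator acts on it by a projection, a Demazure operator, a relabeling of variables, multiplication by a variable, or a relabeling followed by multiplication by a difference of variables. By Monk's rule, its matrix in the Schubert basis has columns of $\ell^1$-norm at most $2d$.

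The Gram matrix of $\tau$ on our spanning set therefore has size $(d!)^2$ and integer entries of absolute value at most $d!\,(2d)^{2d^2}$. Every exceptional prime divides a fixed nonzero minor of maximal size. The logarithm of the absolute value of this minor is at most $\exp(O(d\log d))$, which bounds the number of its prime factors.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}(2)]
If $c$ is small enough, Proposition \ref{count} shows that for large $z$ at most $\sqrt z$ primes satisfy $d(p)\leq c\log z/\log\log z$. Hence the primes with $d(p)<c\log p/\log\log p$ have density $0$.
\end{proof}

\end{document}
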